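\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\Csf}{\mathsf{C}}
\newcommand{\Rsf}{\mathsf{R}}
\newcommand{\Nsf}{\mathsf{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hilb}{\operatorname{Hilb}}

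\title[GW/DT for orbifolds with isolated singularities]{The GW/DT correspondence for Calabi-Yau orbifolds with isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Gromov-Witten/Donaldson-Thomas correspondence, in all genera and all curve classes, for every projective Calabi-Yau 3-orbifold with isolated orbifold points. Such points always violate the hard Lefschetz condition. The correspondence is a linear map depending only on the stabilizer groups. It sends the orbifold vertex of Bryan, Cadman, and Young to a generating function of Hurwitz-Hodge integrals. We show that in each curve class the GW and DT partition functions of the orbifold and of its crepant resolution are four evaluations of one polynomial, and that each of them determines it. The main step is to find all linear relations among orbifold vertices.
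\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Gromov-Witten (GW) and Donaldson-Thomas (DT) theories of a Calabi-Yau threefold (CY3) count its curves as maps and as subschemes respectively. Maulik, Nekrasov, Okounkov, and Pandharipande conjectured that the two partition functions agree after a change of variables \cite{MNOP}. This was proved for toric threefolds in \cite{MOOP}, for the quintic and other complete intersections in \cite{PP}, and for all projective CY3s by Pardon \cite{Pardon}.

Here we prove a GW/DT correspondence for all projective \emph{orbifold} CY3s with isolated orbifold points.

DT theory was extended to orbifolds $\X$ by Bryan, Cadman, and Young \cite{BCY}. They singled out two problems:
\begin{itemize}
\item to compare $DT(\X)$ with $GW(\X)$, and
\item to compare $DT(\X)$ with $DT(Y)$ for a crepant resolution $Y$.
\end{itemize}
They proposed answers, in the form of changes of variables, under the hard Lefschetz condition that every stabilizer element has the same age as its inverse. In that setting the second problem was solved in \cite{BCR}. The first was solved for toric orbifolds with transverse $A_n$ singularities \cite{Zong,RZ,Ross2}; see \cite{BM} for local results in type $D$.

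Less is known without the hard Lefschetz condition. The GW theories of $\X$ and $Y$ have been compared in all genera for $[\C^3/\Z_3]$ \cite{CI,LP}, and recently for other toric CY3 orbifolds \cite{TR}. The degree zero series of $[\C^3/G]$ is studied in \cite{TS}. We know of no earlier GW/DT correspondence for a compact orbifold which fails the condition.

Isolated orbifold points fail it as badly as possible, since every non-trivial stabilizer element violates it. A point with stabilizer of order $r$ contributes $r-1$ variables to the DT partition function, but only $(r-1)/2$ to the GW partition function. We will see that already for $\Z_3$ no change of variables matches the two vertices.

We show that the correspondence is instead \emph{linear}. To each curve class $\beta$ on the coarse space we attach a polynomial $\Nsf_\beta$, with one variable for each exceptional divisor of $Y$ and with coefficients rational in a root of $q=e^{iu}$, such that
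\begin{equation}\label{eq: square}
\begin{aligned}
DT'_\beta(Y)&=\V^{Y}(\Nsf_\beta), &\qquad GW'_\beta(Y)&=\V^{Y}(\Nsf_\beta),\\
DT'_\beta(\X)&=\V^{DT}(\Nsf_\beta), & GW'_\beta(\X)&=\V^{GW}(\Nsf_\beta).
\end{aligned}
\end{equation}
The maps $\V$ are explicit, linear, and injective, and they depend only on the stabilizers. The map $\V^{DT}$ is the orbifold vertex of \cite{BCY}, which counts colored 3D partitions, and $\V^{GW}$ is given by Hurwitz-Hodge integrals. So $DT'_\beta(\X)$ is a finite linear combination of products of orbifold vertices, and replacing each by its GW counterpart produces $GW'_\beta(\X)$. This is Theorem~\ref{thm: global}. It answers both problems for this class of orbifolds, and it also compares $GW(\X)$ with $GW(Y)$ in all genera, with no analytic continuation. We do not treat orbifolds with curves of non-trivial stabilizers.

The key is Theorem~\ref{thm: local}: the DT vertex, the GW vertex, and the vertex of the resolution satisfy exactly the same linear relations. These are the Ward identities of a quantum torus. Given this, degeneration and localization reduce \eqref{eq: square} to Pardon's theorem for $Y$.

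Several of our ideas have precedents. For smooth toric CY3s, quantum torus symmetries of the vertex go back to \cite{ADKMV}, and were developed in \cite{AFS,NT,DP,ELS}. In particular our identities for $\V^Y$ are essentially those of Do and Parker \cite{DP}. The GW orbifold vertex is due to Brini-Cavalieri and Ross \cite{BC,Ross1}. We study it using the framing argument of \cite{LLZ,LLLZ} and evaluation at special weights, as in \cite{OP2}. Pandharipande and Pixton likewise define their descendent correspondence by matching one-leg vertices (see \cite{PP}). Finally, $\Nsf_\beta$ is close in spirit to the Wilson loop expansion proposed for compact CY3s in \cite{HKKW}.

In \S\ref{sec: theories} we define the partition functions. In \S\ref{sec: vertex} we define the three vertices and state the two theorems, and \S\ref{sec: example} illustrates them for $\Z_3$. Theorem~\ref{thm: global} is deduced from Theorem~\ref{thm: local} in \S\ref{sec: global}, using edge terms and signs computed in \S\ref{sec: signs}. Theorem~\ref{thm: local} is proved in \S\ref{sec: local}. An appendix contains a count of colored 2D partitions.

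\section{Orbifold CY3s and their partition functions}\label{sec: theories}

\subsection{Isolated orbifold points}
Throughout, $\X$ is a smooth three-dimensional Deligne-Mumford stack over $\C$ with projective coarse space $X$. We assume that $K_\X\cong\cO_\X$, that $H^1(\cO_\X)=0$, and that only finitely many points $o$ have non-trivial stabilizer.

The stabilizer $G=G_o\subset SL(3,\C)$ acts freely on $\C^3\setminus 0$. It is therefore cyclic \cite{KN}, and its order $r$ is odd. We diagonalize $G$ and write the eigenvalues of $h\in G$ as $e^{2\pi i h_j}$ with $0\le h_j<1$. Then $\age(h)=h_1+h_2+h_3$, and $h$ is \emph{junior} if its age is $1$. Let $h(k)$ be the element with $h_1\equiv k/r$, and put
\[
J=\{\,0<k<r : h(k)\text{ is junior}\,\}.
\]
Coordinate indices are read modulo $3$. A rational number $a$ with odd denominator has a parity, and we write $(-1)^a$ for the corresponding sign.

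\subsection{The DT partition function}
Let $A$ be the quotient of $\Q[\widehat G]$ by the regular representation. Its elements are functions on $G\setminus 1$. Let $\rho_1,\rho_2,\rho_3$ be the characters of the coordinate functions. Each $1-\rho_j$ is invertible in $A$, with inverse defined over $\Z[1/r]$. For $\tau\in A$ put
\[
\langle\tau\rangle=\frac1r\sum_{h\ne1}\tau(h),\qquad
S(\tau)=\big\langle\tau\bar\tau(\rho_1+\rho_2+\rho_3)\big\rangle .
\]
For a $K$-theory class $\alpha$ supported in dimension at most one, with derived fiber $\alpha|_o$, define
\[
\tau_o(\alpha)=\frac{\alpha|_o}{\prod_j(1-\rho_j)},
\]
\[
\chi_0(\alpha)=\chi(\alpha)-\sum_o\langle\tau_o(\alpha)\rangle,\qquad
\sg(\alpha)=\chi(\alpha)+\sum_oS(\tau_o(\alpha)).
\]
By orbifold Riemann-Roch \cite[Appendix A]{BCY}, the numerical class of $\alpha$ is determined by its curve class $\beta\in N_1(X)_\Q$, by $\chi_0(\alpha)$, and by the $\tau_o(\alpha)$.

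Let $DT_\alpha(\X)$ be the Behrend-weighted Euler characteristic of $\Hilb^\alpha(\X)$ \cite{BCY}. It equals the degree of the virtual class \cite{Behrend,GT}. We set
\[
DT_\beta(\X)=\sum_{\alpha\mapsto\beta}(-1)^{\sg(\alpha)}DT_\alpha(\X)\,q^{\chi_0(\alpha)}\prod_oy_o^{\tau_o(\alpha)},
\qquad DT'_\beta(\X)=\frac{DT_\beta(\X)}{DT_0(\X)}.
\]
Here $y^\tau$ is a formal exponential. It will follow from \S\ref{sec: global} that $DT_\beta(\X)$ is a Laurent series in a root of $q$ whose coefficients are finite sums of monomials in $y$, so the quotient makes sense. For a variety, our sign is the usual substitution $q\mapsto-q$.

\subsection{The GW partition function}
Let $\one_h$ be the unit of the twisted sector of $h$, and let $x=\sum x_h\one_h$, summed over the junior elements of all stabilizers. Define
\[
\sum_\beta GW'_\beta(\X)\,\mathsf v^\beta=\exp\Big(\sum_{\beta\ne0}\sum_{g,n\ge0}\frac{u^{2g-2}}{n!}\langle x,\dots,x\rangle^{\X}_{g,n,\beta}\,\mathsf v^\beta\Big).
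\]
By dimension and the divisor equation, this contains all primary invariants of non-zero degree. We put $\hbar=iu$.

\subsection{The resolution}
Let $Y\to X$ be the projective crepant resolution given at each $o$ by the $G$-Hilbert scheme. Its local model $Y_G\to\C^3/G$ is toric \cite{Nakamura}. It has $r$ fixed points and one exceptional divisor $E_h$ for each junior $h$. For a curve class $\gamma$ on $Y$ put $Q^\gamma=\prod Q_h^{E_h\cdot\gamma}$.

We define $DT_\beta(Y)$ and $GW'_\beta(Y)$ by summing over all $\gamma$ that push forward to $\beta$, with weight $Q^\gamma$. We obtain $DT'_\beta(Y)$ by dividing by the series for $\gamma=0$. The same definitions apply if only some of the orbifold points are resolved.

\subsection{Coefficients}
The field $\F=\bigcup_N\C(q^{1/N})$ embeds in
\[
\F_{DT}=\bigcup_N\C((q^{1/N}))\qquad\text{and}\qquad\F_{GW}=\C((\hbar)),
\]
the second by $q^a=e^{a\hbar}$. For the purposes of linear algebra, a series in $x$, $y$, or $Q$ is a function from the set of monomials to one of these fields. We write $[a]=q^{a/2}-q^{-a/2}$.

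\section{The vertex correspondence}\label{sec: vertex}

We now fix one group $G$. In \S\S\ref{ss: fock}--\ref{ss: GW vertex} it may be trivial.

\subsection{Symmetric functions and the Ward operators}\label{ss: fock}
Let $\Lambda$ be the ring of symmetric functions over $\F$, with power sums $p_k$ and Schur functions $s_\lambda$. We identify $s_\lambda$ with the semi-infinite wedge whose occupied positions are $\lambda_j-j+\frac12$. Let $c(\lambda)$ be the sum of the contents of $\lambda$, and let $\Csf s_\lambda=c(\lambda)s_\lambda$ and $\omega s_\lambda=s_{\lambda'}$.

Let $e_{\sigma',\sigma}$ be the normally ordered operator that moves a particle from $\sigma$ to $\sigma'$. Following \cite{OP1}, put
\[
\cE_k(a)=\sum_{\sigma\in\Z+\frac12}q^{a(\sigma-k/2)}e_{\sigma-k,\sigma}+\frac{\delta_{k,0}}{[a]},\qquad (k,a)\ne(0,0).
\]
For $k>0$ we have $\cE_k(0)=k\,\partial/\partial p_k$ and $\cE_{-k}(0)=p_k$. We will use the standard identities
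\begin{equation}\label{eq: E}
\begin{gathered}
[\cE_k(a),\cE_l(b)]=[kb-la]\,\cE_{k+l}(a+b),\qquad \cE_k(a)^\dagger=\cE_{-k}(a),\\
q^{-f\Csf}\cE_k(a)q^{f\Csf}=\cE_k(a+fk),\qquad\omega\,\cE_k(a)\,\omega=(-1)^{k-1}\cE_k(-a).
\end{gathered}
\end{equation}

A \emph{vertex} is a formal sum $\V=\sum\V(s_{\vec\lambda})s_{\vec\lambda}$, where $s_{\vec\lambda}=s_{\lambda^1}\otimes s_{\lambda^2}\otimes s_{\lambda^3}$. By the Hall pairing it is a linear map on $\Lambda^{\otimes3}$. A superscript $(i)$ refers to the $i$th factor.

\begin{defn}
Let $L$ be the lattice of $v\in\Q^3$ with $v_1+v_2+v_3=0$ and $e^{2\pi iv}\in G$. For $0\ne v\in L$ the \emph{Ward operator} is
\[
W_v=\sum_{i=1}^3(-1)^{v_{i+1}}\,\cE^{(i)}_{rv_i}(-v_{i+2}).
\]
We put
\[
\Rsf=\sum_vW_v^\dagger\Lambda^{\otimes3},\qquad\Lambda_J=\F[p_k:k\in J]\subset\Lambda\otimes1\otimes1 .
\]
\end{defn}

\subsection{The DT vertex}
Let $\pi\subset\Z_{\ge0}^3$ be a 3D partition with legs $\vec\lambda$. Our convention is that a box $n$ lies in the $i$th leg if $\lambda^i$ has a cell in row $n_{i+1}$ and column $n_{i+2}$, both counted from $0$. As in \cite{BCY}, let $|\pi|$ be the sum over $n\in\pi$ of one minus the number of legs containing $n$. The color of $n$ is $\rho^n=\rho_1^{n_1}\rho_2^{n_2}\rho_3^{n_3}$. Put
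\[
\vol(\pi)=|\pi|+\sum_i\sum_{\text{cells of }\lambda^i}\big(\text{row}+\tfrac12\big),\qquad
\tau(\pi)=\sum_{n\in\pi}\rho^n\in A,
\]
where the geometric series along the legs are summed formally.

\begin{defn}
Let $M_G=\sum_{\pi\text{ finite}}q^{|\pi|/r}y^{\tau(\pi)}$. The \emph{DT vertex} is
\[
\V^{DT}=\frac1{M_G}\sum_\pi q^{\vol(\pi)/r}\,y^{\tau(\pi)}\,s_{\vec\lambda(\pi)}.
\]
\end{defn}

Up to monomials, its coefficients are the series $\V^G_{\lambda\mu\nu}/\V^G_{\emptyset\emptyset\emptyset}$ of \cite{BCY} in the variables $q_\rho=q^{1/r}y^\rho$. For trivial $G$ we write $M$ and $\V^0$. The coefficients of $\V^0$ lie in $\F$ \cite{ORV}.

\subsection{The GW vertex}\label{ss: GW vertex}
Let $T_0\subset(\C^*)^3$ be the Calabi-Yau torus. Its tangent weights $w=(w_1,w_2,w_3)$ satisfy $w_1+w_2+w_3=0$. Let $\langle\cdots\rangle_g$ denote the equivariant GW invariants of $[\C^3/G]$, with $\psi$ classes taken on the coarse curve. The class dual to $\one_h$ is $\one^h=r\,\mathsf e_h\one_{h^{-1}}$, where $\mathsf e_h=w_1w_2w_3$ if $h=1$ and $\mathsf e_h=1$ otherwise. The non-zero unstable invariants that we need are
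\begin{equation}\label{eq: unstable}
\Big\langle\frac{\one^1}{z-\psi}\Big\rangle_0=z,\quad
\Big\langle\frac{\one^h}{z-\psi},\one_h\Big\rangle_0=1,\quad
\Big\langle\frac{\one^h}{z-\psi},\frac{\one^{h^{-1}}}{z'-\psi}\Big\rangle_0=\frac{r\,\mathsf e_h}{z+z'}.
\end{equation}

Given a leg $i$ and $k\ge1$, let $h\in G$ satisfy $h_i\equiv k/r$. Put $z=rw_i/k$ and $\epsilon=\lfloor k/r\rfloor+\age(h)-1\ge0$, and define
\[
\phi_{i,k}=(-1)^{h_{i+1}}\frac{z^{\age(h)-1}}{\lfloor k/r\rfloor!}\prod_{j=1}^{\epsilon}\Big(\frac{w_{i+2}}z-h_{i+2}+j\Big)\cdot\frac{\one^h}{z-\psi}.
\]
With $\Phi=\hbar\sum_{i,k}\phi_{i,k}\,p_k^{(i)}/k$, set
\[
\cZ(w)=\exp\Big(\sum_{g,n\ge0}\sum_{l\ge1}\frac{u^{2g-2}}{n!\,l!}\big\langle x^{\otimes n},\Phi^{\otimes l}\big\rangle_g\Big).
\]
Its coefficients are rational functions of $w$, homogeneous of degree zero.

\begin{defn}
Let $f_i(w)=-w_{i+2}/(rw_i)$. The \emph{GW vertex} is
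\[
\V^{GW}=\prod_iq^{-f_i(w)\Csf^{(i)}}\,\cZ(w).
\]
\end{defn}

We show in Proposition~\ref{prop: framing} that it does not depend on $w$.

\subsection{The vertex of the resolution}\label{ss: Y vertex}
The web diagram of $Y_G$ is a planar trivalent graph with three external legs. We orient the plane so that legs $1,2,3$ are in cyclic order. Let $\eta$ be the junior element with $\eta_i=1/r$. Then the $i$th leg meets $E_\eta$, and the tangent weights at its vertex are, in cyclic order,
\begin{equation}\label{eq: Y weights}
(rw_i,\ \ w_{i+1}-\eta_{i+1}rw_i,\ \ w_{i+2}-\eta_{i+2}rw_i).
\end{equation}

\begin{defn}
To obtain $\V^Y$, place $\V^0$ at each vertex of the web. Contract along each compact edge $e$ with the pairing
\begin{equation}\label{eq: smooth pairing}
s_\lambda\otimes s_\mu\mapsto\delta_{\lambda'\mu}(-1)^{m|\lambda|}q^{(m+1)c(\lambda)}Q^{|\lambda|[e]}.
\end{equation}
Here $m$ is the degree of the normal line bundle whose direction follows $e$ at the end carrying $s_\lambda$. Finally, apply to the $i$th leg the operator
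\begin{equation}\label{eq: leg}
s_\lambda\mapsto(-1)^{\eta_{i+1}|\lambda|}q^{\eta_{i+2}c(\lambda)}Q_\eta^{|\lambda|}s_\lambda .
\end{equation}
\end{defn}

The values of $\V^Y$ are series in $Q$ with coefficients in $\F$.

\subsection{The main theorems}

\begin{theorem}\label{thm: local}
We have $\Lambda^{\otimes3}=\Lambda_J\oplus\Rsf$. Each of $\V^{DT}$, $\V^{GW}$, and $\V^Y$ has kernel exactly $\Rsf$. This remains true after extending scalars to $\F_{DT}$ for $\V^{DT}$, to $\F_{GW}$ for $\V^{GW}$, and to either field for $\V^Y$.
\end{theorem}

Consequently there is a unique $\F$-linear isomorphism $\Psi_G$ from the span of the DT vertices to the span of the GW vertices such that
\[
\Psi_G\big(\V^{DT}(s_{\vec\lambda})\big)=\V^{GW}(s_{\vec\lambda})\qquad\text{for all }\vec\lambda .
\]
For $\X$ we take tensor products over the orbifold points, and we denote the results again by $\V^{DT}$, $\V^{GW}$, $\V^Y$, and by $\Psi$.

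\begin{theorem}\label{thm: global}
Let $\X$ be a projective orbifold CY3 with isolated orbifold points, and let $\beta$ be a curve class on $X$. There is a unique polynomial $\Nsf_\beta\in\bigotimes_o\Lambda_{J_o}$ such that
\[
DT'_\beta(\X)=\V^{DT}(\Nsf_\beta),\qquad GW'_\beta(\X)=\V^{GW}(\Nsf_\beta),
\]
\[
DT'_\beta(Y)=\V^Y(\Nsf_\beta)=GW'_\beta(Y).
\]
Each of the four series determines $\Nsf_\beta$, and hence the other three. In particular $DT'_\beta(\X)$ lies in the domain of $\Psi$, and
\[
GW'_\beta(\X)=\Psi\big(DT'_\beta(\X)\big).
\]
Moreover $\Nsf_\beta$ is invariant under the substitution $q\mapsto q^{-1}$, $p_k\mapsto-p_k$.
\end{theorem}

\section{Example: points of type $\frac13(1,1,1)$}\label{sec: example}

\subsection{The three vertices}
Let $G=\Z_3$, so that $J=\{1\}$ and $\Lambda_J=\F[p_1]$. Write $\rho=\rho_1=\rho_2=\rho_3$ and $q_j=q^{1/3}y^{\rho^j}$. The leading terms are
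\begin{gather*}
\V^{DT}(p_1)=q^{1/6}y^{1/(1-\rho)}(1+2q_1-q_0+\cdots),\\
\V^{GW}(p_1)=\frac x\hbar+\cdots,\qquad\V^Y(p_1)=\frac Q{[1]}+\cdots .
\end{gather*}
The vectors $v=\frac13(2,-1,-1)$ and $v=(1,-1,0)$ give the one-leg relations
\[
q^{1/6}\,\V(s_{2})=q^{-1/6}\,\V(s_{11}),\qquad\V(p_3)=-\V(1)/[1],
\]
valid for all three vertices.

A compact example is $[E^3/\Z_3]$, where $E$ is the elliptic curve with an automorphism of order $3$. It has $27$ orbifold points. Its DT series in $q$ and $54$ further variables, and its GW series in $u$ and $27$ further variables, are both encoded by polynomials $\Nsf_\beta$ in $27$ variables.

\subsection{There is no change of variables}
By Lemma~\ref{lem: minors} below, the DT vertex is a limit of minors of matrices. So it satisfies the Pl\"ucker relation
\[
\V(1)\V(s_{22})-\V(s_1)\V(s_{21})+\V(s_2)\V(s_{11})=0 .
\]
The left side is unchanged by $q^{f\Csf}$. For $\V=\cZ(w)$ it equals
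\[
\tfrac1{12}\big(F_{1111}+6F_{11}^2+3F_{22}-4F_{13}\big),\qquad F_\mu=(\log\cZ)(p_\mu).
\]
Modulo $x^2$ and $\hbar$, only genus zero three-point invariants contribute. With $t=w_3/w_1$ they give $F_{22}=-(2t+1)^2x/3$ and $F_{13}=-t(t+1)x$. So the left side is $-x/12+\cdots$, which is not zero. Hence $\Psi_{\Z_3}$ is not the restriction of a ring homomorphism.

\section{Proof of Theorem~\ref{thm: global}}\label{sec: global}

\subsection{Overview}
We assume Theorem~\ref{thm: local}. We degenerate $\X$ so that an orbifold point moves into a toric component, and we localize there. The outcome is that, within either theory, the orbifold and its resolution are given by the \emph{same} linear combination of their vertices. Pardon's theorem and the injectivity of $\V^Y$ then show that the two theories also use the same combination.

\subsection{The capped toric models}\label{ss: capped}
The fan of $[\C^3/G]$ is the cone over the triangle $\{v_j\ge0,\ \sum v_j=1\}$. To its side $v_i=0$ attach the unimodular triangle with apex $e_{i+1}+e_{i+2}-\eta$, with $\eta$ as in \S\ref{ss: Y vertex}. This gives a toric orbifold CY3 $\U$ in which each axis is closed up by a smooth chart, its \emph{cap}. Let $\U^Y$ be its resolution by $Y_G$.

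Let $e$ be a compact edge of $\U$ or $\U^Y$. One end is smooth. Let $r\ge1$ be the order of the stabilizer at the other, \emph{near}, end. Label the weights there cyclically as $(w_1,w_2,w_3)$, with $w_1$ along $e$. If the normal line bundles $L_2,L_3$ have degrees $m_2,m_3$, then the weights at the far end are, in cyclic order,
\begin{equation}\label{eq: far}
(-rw_1,\ \ w_3-m_3rw_1,\ \ w_2-m_2rw_1).
\end{equation}
Since $m_2+m_3=-1-1/r$ is even, $m_2$ and $m_3$ have a common parity $m_e$. The framings $f_1$ at the two ends differ by the constant $\delta_e=m_2+1/r$.

\begin{prop}\label{prop: gluing}
The following hold on $\U$ and on $\U^Y$.
\begin{enumerate}
\item[(a)] The localization sum for $GW'$ is obtained, term by term, by placing $\cZ$ at each vertex and contracting along each $e$ with $s_\lambda\otimes s_\mu\mapsto\delta_{\lambda'\mu}(-1)^{m_e|\lambda|}$.
\item[(b)] Let $Z$ be a compact torus-invariant substack of dimension at most one, with ideal $I$. Let $\pi_P$ be its 3D partition at a vertex $P$, whose stabilizer has order $r_P$. Let $\lambda_e$ be its leg at the near end of $e$. Then $\tau(\cO_Z)=\tau(\pi_P)$ at the orbifold point, and
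\[
(-1)^{\dim\Ext^1_0(I,I)+\sg(\cO_Z)}q^{\chi_0(\cO_Z)}=\prod_Pq^{\vol(\pi_P)/r_P}\prod_e(-1)^{m_e|\lambda_e|}q^{\delta_ec(\lambda_e)}.
\]
\end{enumerate}
\end{prop}

We prove this in \S\ref{sec: signs}. By \eqref{eq: Y weights} and \eqref{eq: far}, passing from $\U$ to $\U^Y$ changes $m_e$ by $\eta_{i+1}$ and $\delta_e$ by $\eta_{i+2}$ on the $i$th axis. These changes are exactly absorbed by \eqref{eq: leg}. So in either theory, $\U^Y$ is computed from $\V^Y$ with the same cap factors that compute $\U$ from the orbifold vertex.

\subsection{Excision of one orbifold point}
Fix $o$. Let $\X_1$ be $\X$ resolved at any subset of the \emph{other} orbifold points, and let $\X_2$ be $\X_1$ resolved at $o$. Fix a monomial in the variables belonging to the other points. In the next statement, all series stand for their coefficient of this monomial.

\begin{prop}\label{prop: excision}
There are $\xi\in\Lambda^{\otimes3}\otimes\F_{DT}$ and $\xi'\in\Lambda^{\otimes3}\otimes\F_{GW}$ such that
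\begin{align*}
DT_\beta(\X_1)&=M_G\V^{DT}(\xi),& GW'_\beta(\X_1)&=\V^{GW}(\xi'),\\
DT_\beta(\X_2)&=M^r\V^{Y}(\xi),& GW'_\beta(\X_2)&=\V^{Y}(\xi').
\end{align*}
The degrees of $\xi$ and $\xi'$ are at most $C\,(H\cdot\beta)$, where $H$ is ample on $X$ and $C$ depends only on $(X,H)$.
\end{prop}

\begin{proof}
\emph{Step 1: degeneration.} Blow up $o\times0$ in $\X_1\times\mathbb A^1$. The special fiber is $\widetilde\X\cup_\D\cP_1$, where
\[
\widetilde\X=\mathrm{Bl}_o\X_1,\qquad\cP_1=[\PP^3/G],\qquad\D=[\PP^2/G].
\]
The proper transform of $o\times\mathbb A^1$ misses $\D$. Resolving along it by the relative $G$-Hilbert scheme gives a degeneration of $\X_2$ to $\widetilde\X\cup_\D\cP_2$, with $\cP_2\setminus\D=Y_G$.

We apply the degeneration formulas for smooth Deligne-Mumford stacks of Abramovich-Fantechi \cite{AF} and Zhou \cite[Theorem 1.2]{Zhou}. They write an invariant of $\X_j$ as a finite sum, over splittings of the discrete data, of a relative invariant of $(\widetilde\X,\D)$ times a relative invariant of $(\cP_j,\D)$. The boundary insertions run over dual bases of cohomology. In GW theory this is the cohomology of powers of the rigidified inertia stack of $\D$, and in DT theory it is that of $\Hilb(\D)$. The first factor and the numerical coefficients do not depend on $j$.

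The class $H-\varepsilon\D$ is nef on $\widetilde\X$ for small $\varepsilon>0$. So the degree of the curve in $\cP_j$ against $\D$ is at most $(H\cdot\beta)/\varepsilon$.

\smallskip
\emph{Step 2: fixed loci.} Lift the boundary insertions to $T_0$-equivariant cohomology, which is possible because the spaces are smooth and projective. Then localize on $(\cP_j,\D)$ \cite{GP,CKL}. By the \emph{center} we mean the origin of $\cP_1$ or the exceptional locus of $\cP_2$.

All $T_0$-orbits in $\cP_j\setminus\D$ off the toric curves have dimension two. So fixed curves there are supported on toric curves.

Moreover, fixed substacks are monomial and rigid on each chart. Indeed, let $R$ be an Artinian local ring. Let $I\subset R[\zeta_1,\zeta_2,\zeta_3]$ be a $T_0$-invariant ideal whose quotient is flat and supported on the axes, and put $t=\zeta_1\zeta_2\zeta_3$. The weight spaces of $I$ are $g_n(t)R[t]\zeta^n$, where $\min_j n_j=0$ and $g_n$ is monic. Multiplication by $\zeta_j$ and by $t/\zeta_j$ shows that the $g_n$ of neighboring weights differ by a power of $t$. Far from the axes $g_n=1$, so $I$ is monomial.

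A fixed locus therefore consists of an \emph{inner datum} at the center and an \emph{outer datum}, joined along three legs. In DT theory the inner datum is a compatible set of 3D partitions. In GW theory it is the part of the localization graph over the center. The outer datum is everything else, and we include in it the factor from $\widetilde\X$. The sizes of the legs are bounded by Step 1.

We claim that each contribution is a product of two factors. One depends only on the outer datum, and not on $j$. The other is the term of the inner datum in
\[
\cZ(w)\ \text{ or }\ \prod_iq^{f_i(w)\Csf^{(i)}}\V^Y\quad\text{(GW)},\qquad M_G\V^{DT}\ \text{ or }\ M^r\V^Y\quad\text{(DT)}.
\]
Here in GW theory we use that $\V^0$ is also the GW vertex of the trivial group (\S\ref{ss: ward Y}). The claim holds for the capped models, by Proposition~\ref{prop: gluing} and the remark after it. So it is enough to show that changing the inner datum, with the legs fixed, has the same effect here as there. This includes changing $j$.

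\smallskip
\emph{Step 3: the claim in GW theory.} Normalize the domain at the nodes which join the covers of the legs to the center. Only the Euler class of the deformation complex of such a cover involves both data. By the Lefschetz formula, the character of that complex is a sum of one term from each end of the leg. The term from the far end cancels when we compare $j=1$ with $j=2$. So the comparison is the same as between $\U$ and $\U^Y$.

\smallskip
\emph{Step 4: the claim in DT theory.} Write $\mathcal K=R\mathcal Hom(I,I)_0$. Extend an inner datum to the capped model by continuing its legs straight through the caps. Then $R\Gamma(\mathcal K)$ has no $T_0$-invariants. For $\Ext^1_0$ this is Step 2, for $\Ext_0^2$ it follows by Serre duality, and the other groups vanish.

On the complement of the center, $R\Gamma(\mathcal K)$ is the sum over the caps of
\[
\C[\zeta]\otimes T_{\lambda}\Hilb(\C^2)[-1].
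\]
This has finite-dimensional weight spaces. It has no invariants, because no tangent weight of $\Hilb(\C^2)$ at a monomial ideal has two equal coordinates. So the local cohomology of $\mathcal K$ along the center also has finite-dimensional weight spaces and no invariants. It depends only on the inner datum.

Now return to $(\cP_j,\D)$. The obstruction theory relative to the stack of expansions is given by $R\Gamma(\mathcal K)$. We have just seen that its invariant part is unchanged by restriction to the complement of the center. That restriction, with its Kodaira-Spencer map, depends only on the outer datum. Hence changing the inner datum gives isomorphic fixed loci with equal virtual classes.

The virtual normal bundles differ by the difference of the two local cohomologies, just as in the capped models. The changes in $\chi$, $\tau_o$, and the $E_h\cdot\gamma$ are also local to the center, and hence so are the changes in $\chi_0$ and $\sg$. This proves the claim.

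\smallskip
\emph{Step 5: summation.} Each equivariant integral is a polynomial in $w$ whose constant term is the invariant we want. The inner factors have degree zero in $w$. We may therefore keep only the degree zero part of the outer factors, and evaluate at a point $w$ with $w_1/w_2$ irrational. Summing the outer factors with given legs defines $\xi$. It also defines $\xi'$, once we absorb the operators $q^{f_i\Csf^{(i)}}$.

Two points need checking in DT theory. First, Zhou's formula fixes a numerical class on the total space of the degeneration. By Riemann-Roch, such a class is determined by $\beta$, by the exponents of $q$, $y$, and $Q$, and by its Chern character on the twisted sectors contained in $\D$. The last of these vanishes for classes from the general fiber, and it depends only on the outer datum. So the same outer data occur for every inner datum.

Second, the coefficients of $\xi$ must lie in $\F_{DT}$. Complete all outer data with given legs by one fixed inner datum. Each power of $q$ then comes from a single moduli space of finite type. The powers are bounded below. Otherwise, by adding general points, we would find substacks with arbitrarily many isolated points in one such space.
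\end{proof}

\subsection{Conclusion}
By Theorem~\ref{thm: local} we may take $\xi$ and $\xi'$ in a fixed finite-dimensional subspace of $\Lambda_J$, with scalars extended.

Consider the series $DT_\beta$ of all partial resolutions of $\X$ together. They form one function on a product $\prod_o(\mathcal I_o\sqcup\mathcal I_o')$, where $\mathcal I_o$ and $\mathcal I'_o$ are the sets of monomials in $y_o$ and in $Q_o$. Proposition~\ref{prop: excision} says that in each argument separately, this function lies in a fixed finite-dimensional space. So it lies in the tensor product of these spaces. That is, there is $\xi_\beta\in(\bigotimes_o\Lambda_{J_o})\otimes\F_{DT}$ with
\[
DT_\beta(\X)=\prod_oM_{G_o}\cdot\V^{DT}(\xi_\beta),\qquad DT_\beta(Y)=\prod_oM^{r_o}\cdot\V^Y(\xi_\beta).
\]
By the degree bound, $\xi_0$ is a scalar. The constant term of $\V^Y(1)$ is $1$. So $\Nsf^{DT}=\xi_\beta/\xi_0$ satisfies
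\[
DT'_\beta(\X)=\V^{DT}(\Nsf^{DT}),\qquad DT'_\beta(Y)=\V^Y(\Nsf^{DT}).
\]
In the same way there is $\Nsf^{GW}$, with coefficients in $\F_{GW}$, such that
\[
GW'_\beta(\X)=\V^{GW}(\Nsf^{GW}),\qquad GW'_\beta(Y)=\V^Y(\Nsf^{GW}).
\]

We now use the correspondence for the smooth projective CY3 $Y$. For every $\gamma$, the series $DT'_\gamma(Y)$ equals the stable pairs series and is the expansion of a rational function of $q$ \cite{Bridgeland}. The expansion of this function at $q=e^{iu}$ is $GW'_\gamma(Y)$ \cite{Pardon}.

So $\Nsf^{DT}$ and $\Nsf^{GW}$ solve the same linear system, and that system has coefficients in $\F$. Since $\V^Y$ is injective, the solution is unique and is defined over $\F$. We call it $\Nsf_\beta$. Each series determines it, because a tensor product of injective maps is injective.

Finally, $\cZ(w)$ and the operators $\hbar\Csf^{(i)}$ are invariant under $\hbar\mapsto-\hbar$, $p_k\mapsto-p_k$. Hence so is $\V^{GW}$. As $GW'_\beta(\X)$ is even in $\hbar$, the symmetry of $\Nsf_\beta$ follows from uniqueness. \qed

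\section{The edge terms and the signs}\label{sec: signs}

We prove Proposition~\ref{prop: gluing}, with the notation of \S\ref{ss: capped}. This section does not use Theorem~\ref{thm: local}.

\subsection{GW theory}\label{ss: GW edge}
Let $\varphi$ be the degree $k$ cover of $e$. Let $h$, $z$, $\epsilon$ be as in the definition of $\phi_{1,k}$. In the localization formula, $\varphi$ contributes the following:
\begin{itemize}
\item the automorphism factor $1/k$;
\item the insertions $\one^h/(z-\psi)$ and $\one^1/(-z-\psi)$ at its two ends, with the conventions \eqref{eq: unstable};
\item the inverse Euler class of the moving part of $\chi(\varphi^*T)$.
\end{itemize}
In the last factor, the direction along $e$ gives $1/\big(\lfloor k/r\rfloor!\,z^{\lfloor k/r\rfloor}\,k!\,(-z)^k\big)$.

For $j=2,3$ put $a_j=w_j/z$ and $a_j'=km_j-a_j$. The weights of $\chi(\varphi^*L_j)$ are $z(a_j-\sigma)$ for $\sigma=h_j,h_j+1,\dots,km_j$. Their virtual number is $R_j=km_j-h_j+1$. So the normal directions give
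\begin{equation}\label{eq: gamma}
z^{-R_3}(-z)^{-R_2}\cdot\frac{\Gamma(h_2-a_2)}{\Gamma(a_3-h_3+1)}\cdot\frac{\Gamma(-a_3')}{\Gamma(a_2'+1)}.
\end{equation}
The two quotients are the products that appear in $\phi_{1,k}$ at the near and far ends. We have $R_2+R_3=-\epsilon-(k-1)$, so
\[
z^{-R_3}(-z)^{-R_2}=(-1)^{R_3+\epsilon}z^\epsilon(-z)^{k-1},\qquad R_3+\epsilon=km_3+k/r+h_2 .
\]
Thus $\varphi$ contributes the two insertions $\phi$ and the factor $u^2(-1)^{k(m_e+1)}/k$, where $u^2$ accounts for the genus. Since $u^2=-\hbar^2$, this is the contraction for which $p_k\otimes p_k\mapsto(-1)^{k-1}(-1)^{km_e}k$. That proves (a).

\subsection{DT theory}
By \cite[\S5.2]{BCY}, $\cO_Z$ is a signed sum of classes $K_a$ in equivariant $K$-theory. There is one line bundle $L_2^{-j}L_3^{-l}$ on $e$ for each cell of $\lambda_e$ in row $j$ and column $l$. The remaining classes are characters supported at the vertices $P$, with signed count $|\pi_P|$. The statement about $\tau$ follows at once.

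A character at $P$ has $\chi_0=1/r_P$. The line bundle has
\[
\chi_0=-m_2j-m_3l+\tfrac12\big(1+\tfrac1r\big)=\tfrac1r\big(j+\tfrac12\big)+\big(l+\tfrac12\big)+\delta_e(l-j).
\]
This gives the power of $q$.

For the sign we use the formula of \cite[\S6.2]{BCY}. Modulo $2$,
\[
\dim\Ext^1_0(I,I)\equiv\chi(\cO_Z)+\sum_a\big(1+\dim\Ext^1(K_a,K_a)\big)+\sum_{a<b}\chi(K_a,K_b).
\]
Only twisted sectors contribute to the Euler pairing of classes of dimension at most one. With $\tau_a=\tau(K_a)$, Riemann-Roch gives
\[
\chi(K_a,K_b)=\Big\langle\bar\tau_a\tau_b\sum_j(\rho_j-\bar\rho_j)\Big\rangle\equiv S(\tau_a+\tau_b)-S(\tau_a)-S(\tau_b).
\]
Therefore
\[
\dim\Ext^1_0(I,I)+\sg(\cO_Z)\equiv\sum_a\big(1+\dim\Ext^1(K_a,K_a)+S(\tau_a)\big).
\]
The summand is $1+3+0$ at a smooth point and $1+0-3/r$ at the orbifold point. Both are even.

For a line bundle on $e$, Serre duality gives $1+\dim\Ext^1\equiv1+\chi(L_2)\equiv\lfloor m_2\rfloor$. This finishes the case $r=1$. For $r>1$ write $h(1)=\frac1r(1,b,c)$, so that $b+c=r-1$ and $m_2=\lfloor m_2\rfloor+b/r$. The elementary identity
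\[
\Big\langle\frac{\rho_1^a}{(1-\rho_1)(1-\bar\rho_1)}\Big\rangle=\frac{r^2-1}{12r}-\frac{a(r-a)}{2r}\qquad(0\le a\le r)
\]
gives $S(\tau_a)=\frac{r^2-1}{4r}-\frac{r-1+bc}r\equiv b$. So the summand is again congruent to $m_e$. That proves (b). \qed

\section{Proof of Theorem~\ref{thm: local}}\label{sec: local}

\subsection{Overview}
Let $\Lambda_{\le d}\subset\Lambda\otimes1\otimes1$ be the part of degree at most $d$. Let $\nu(d)$ be the number of partitions of size at most $d$ with all parts in $J$. We prove three statements.
\begin{enumerate}
\item[(i)] $\Lambda^{\otimes3}=\Lambda_J+\Rsf$, and $\Lambda_{\le d}\subset(\Lambda_J\cap\Lambda_{\le d})+\Rsf$.
\item[(ii)] Each of the three vertices is annihilated by every $W_v$.
\item[(iii)] Each of the three vertices has rank at least $\nu(d)$ on $\Lambda_{\le d}$, over the extended field.
\end{enumerate}
By (ii) the vertices vanish on $\Rsf$. By (i) and (iii) they are injective on $\Lambda_J$. The theorem follows.

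\subsection{The algebra of the Ward operators}

\begin{proof}[Proof of (i)]
Let $\Sigma$ be a set of positive integers, and choose any $a_k\in\Q$ for $k\in\Sigma$. The degree $d$ part $\Lambda_d$ of $\Lambda$ is spanned by the spaces $\cE_{-k}(a_k)\Lambda_{d-k}$ for $k\in\Sigma$, together with the $p_\mu$ that have no part in $\Sigma$. Indeed, this says that a matrix of Laurent polynomials in a root of $q$ has full rank. That is clear at $q=1$, where $\cE_{-k}(a_k)=p_k$.

For each $k\ge1$ choose $v\in L$ with $rv_2=k$ and $v_3<0$. Then $W_v^\dagger$ is $\pm\cE^{(2)}_{-k}(-v_1)$ plus terms that do not raise the total degree on legs $2$ and $3$. We make the same choice with these two legs exchanged. By induction on that total degree, every element is congruent modulo $\Rsf$ to an element of $\Lambda\otimes1\otimes1$.

Now let $k\ge1$ with $k\notin J$. Either $r$ divides $k$, or $\lfloor k/r\rfloor+\age h(k)\ge2$. In both cases there is $v\in L$ with $rv_1=k$ and $v_2,v_3\le0$. On $\Lambda\otimes1\otimes1$ the operator $W_v^\dagger$ acts as $\pm\cE_{-k}(-v_3)$ plus a scalar. Take $\Sigma$ to be the complement of $J$ and use induction on the degree.
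\end{proof}

Call $v\in L$ \emph{good} if two of its coordinates are positive.

\begin{lemma}\label{lem: good}
If $\V$ is an eigenvector of $W_v$ for all good $v$, then $W_v\V=0$ for all $v\ne0$.
\end{lemma}

\begin{proof}
The number $r(v_{i+2}v_i'-v_iv'_{i+2})$ does not depend on $i$. So by \eqref{eq: E}, $[W_v,W_{v'}]$ is a non-zero multiple of $W_{v+v'}$ whenever $v$ and $v'$ are not parallel.

Given $v$, choose good $a$ and $b$ with $a_1<0$ and $b_2<0$, such that the first two coordinates of $a+b$ are negative and $a+b$ is not parallel to $v$. After multiplying $a$ and $b$ by a large integer, $v-a-b$ is good. Then $W_v$ is a multiple of $[W_{v-a-b},[W_a,W_b]]$, which annihilates $\V$.
\end{proof}

\subsection{The Ward identities for the DT vertex}
We show that $W_v$ comes from a symmetry of the Kasteleyn operator.

Project $\Z^3$ to the plane by $n\mapsto(n_1-n_2,n_2-n_3,n_3-n_1)$. The image is the vertex set of a triangular lattice. Its black triangles are indexed by $b\in\Z^3$ with $\sum b_j=1$, and $b$ has vertices $b-e_j$. Its white triangles are indexed by $d\in\Z^3$ with $\sum d_j=2$, and $d$ has neighbors $d-e_j$.

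The surface of a 3D partition projects to a lozenge tiling. A unit square normal to the $i$th axis, with lowest corner $n$, becomes a lozenge $\{d,d-e_{i+1}\}$ with $d_i=n_i-n_{i+1}$. In \emph{gauge $i$} we give this lozenge the weight
\[
\kappa_d^i=q^{(d_i-1/2)/r}\,y^{-\rho^n/(1-\rho_i)},
\]
and we give weight $1$ to lozenges of the other two kinds. In each gauge, adding a box $n$ multiplies the weight by $q^{1/r}y^{\rho^n}$.

A \emph{solution} in gauge $i$ is a function $g^i$ on black triangles such that
\begin{equation}\label{eq: kast}
g^i(d-e_i)+g^i(d-e_{i+2})+\kappa_d^i\,g^i(d-e_{i+1})=0
\end{equation}
for all white $d$. Direct substitution shows that solutions in gauges $1$ and $2$ correspond under
\[
g^1(b)=q^{(b_1b_2-b_2b_3-b_1)/2r}\,y^{\rho^n/((1-\rho_1)(1-\rho_2))}\,g^2(b),
\]
where $n$ projects to $b-e_3$. We identify gauges $2$ and $3$ by the cyclic shift of this formula.

Let $v$ be good. By symmetry assume that $v_3<0$. Put $k_i=rv_i$ and $a=-(k_3,k_1,k_2)$. The vector $a$ is the projection of $(-k_3,0,k_1)$, which has trivial color. So translation by $a$ preserves all the powers of $y$ above. Define
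\[
(Tg)^i(b)=q^{a_i(1/2-b_{i+1}-a_{i+1}/2)/r}\,g^i(b+a).
\]
Again by substitution, $T$ takes solutions to solutions, and the three formulas define the same operator.

Let $\Delta_N$ be the union of the triangles with all coordinates at most $N$, and let $\mathcal S_N$ be the module of solutions on $\Delta_N$. \emph{Side $i$} consists of the $3N$ black triangles with $b_i=N$. We label them by $\sigma=\frac12-b_{i+1}$, so that $-N<\sigma<2N$, and we put
\[
\ell^i_\sigma(g)=(-1)^{\sigma-1/2}g^i(b).
\]
By \eqref{eq: kast}, a solution is freely determined by its values on any one side.

Suppose each $\lambda^i$ has at most $N$ rows and $2N$ columns. Call the positions $\lambda_j^i-j+\frac12$ for $1\le j\le N$ the \emph{dents} of side $i$. Let $V_N(\vec\lambda)$ be the sum of $q^{\vol(\pi)/r}y^{\tau(\pi)}$ over those $\pi$ with legs $\vec\lambda$ in which every box with $n_i-n_{i+1}\ge N$ lies in the $i$th leg. Then $V_N(\vec\lambda)$ tends $q$-adically to $M_G\V^{DT}(s_{\vec\lambda})$. Two legs share at most $|\lambda^i||\lambda^j|$ boxes, so
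\begin{equation}\label{eq: order}
r\cdot\operatorname{ord}_qV_N(\vec\lambda)\ge-\sum_{i<j}|\lambda^i||\lambda^j|.
\end{equation}

\begin{lemma}\label{lem: minors}
There is a generator $\Omega$ of $\det\mathcal S_N^*$ such that for all $\vec\lambda$,
\[
\bigwedge_{i=1}^3\bigwedge_{j=1}^N\ell^i_{\lambda_j^i-j+1/2}=V_N(\vec\lambda)\,\Omega .
\]
\end{lemma}

\begin{proof}
Up to a fixed unit, the wedge is the determinant of the square matrix whose rows are the equations \eqref{eq: kast} and the $3N$ functionals. Its terms are the tilings of $\Delta_N$ with the dents removed. Extend such a tiling across side $i$, invariantly in the direction of the $i$th axis, and fill the three remaining sectors with frozen lozenges. This identifies the tilings with the 3D partitions counted by $V_N(\vec\lambda)$.

Each of them is built from the empty partition by moves of two kinds. The first adds a box $n$ over the interior of $\Delta_N$. It changes the permutation by a $3$-cycle, and so multiplies the term by $q^{1/r}y^{\rho^n}$.

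The second adds a box $n$ with $n_i-n_{i+1}=N$, together with the ray beyond it. It moves a dent from $\sigma$ to $\sigma+1$. The permutation changes by a transposition, whose sign is cancelled by the sign in $\ell^i_\sigma$. Computing in gauge $i$, the term is multiplied by $q^{(1/2-N)/r}y^{\rho^n/(1-\rho_i)}$.

In both cases the factor equals the change in $q^{\vol(\pi)/r}y^{\tau(\pi)}$.
\end{proof}

\begin{prop}\label{prop: ward DT}
$W_v\V^{DT}=0$ for all $v$.
\end{prop}

\begin{proof}
Keep $v$ as above. Since $a_1>0$ and $a_2,a_3<0$, the translate $\Delta_N+a$ leaves $\Delta_N$ only across side $1$. A solution on $\Delta_N$ extends uniquely across that side if we require it to vanish on the new black triangles with $b_3=N$. Extending, applying $T$, and restricting gives an endomorphism $T_N$ of $\mathcal S_N$.

Fix $\vec\lambda$ and let $N$ grow. Constants $C$ may depend on $v$ and $\vec\lambda$ but not on $N$. Let $G_t(\sigma)$ be the value of $g^i$ at level $b_i=t$ and position $\sigma$. Then \eqref{eq: kast} reads
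\[
G_{t-1}(\sigma)+G_t(\sigma)+\kappa\,G_t(\sigma+1)=0,\qquad\operatorname{ord}_q\kappa=(t-\tfrac12)/r .
\]
Use this to pass between levels $N$ and $N+a_i$. For a dent $\sigma$ with $\sigma+k_i>-N$ we find
\begin{equation}\label{eq: side}
\ell_\sigma^i\circ T_N=(-1)^{v_{i+1}}q^{-v_{i+2}(\sigma+k_i/2)}\Big(\ell^i_{\sigma+k_i}+\sum_{l\ge1}t^i_{\sigma,l}\,\ell^i_{\sigma+k_i+l}\Big),
\end{equation}
where $\operatorname{ord}_qt^i_{\sigma,l}\ge l(N-C)/r$.

The remaining dents lie on side $3$, within a bounded distance of its corner with side $1$. For these, $\ell_\sigma^3\circ T_N$ depends only on values in a triangle of bounded size at that corner, by our choice of extension. It is therefore a combination of the $\ell^3_{\sigma'}$ with $\sigma'<-N+C$. All such $\sigma'$ are dents, and the coefficients do not depend on $\vec\lambda$.

Now apply $T_N$ as a derivation to the wedge in Lemma~\ref{lem: minors}. The result is $\operatorname{tr}(T_N)V_N(\vec\lambda)\Omega$. Expanding it gives terms of three kinds.
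\begin{itemize}
\item The leading terms of \eqref{eq: side} give $(W_vV_N)(\vec\lambda)$.
\item The diagonal terms replace a dent by itself. They give $V_N(\vec\lambda)$ times a scalar. This scalar differs from its value for empty legs by a bounded number of terms with $|\sigma|\le C$ and $l=-k_3\ge1$. These tend to zero.
\item Every other non-zero term moves a dent $\sigma$ to an empty position $\sigma+k_i+l$ with $l\ge1$. Then $|\sigma|\le l+C$, and the new leg has size at most $l+C$. By \eqref{eq: order}, the term has order at least $l(N-C)/r-Cl$. This tends to infinity uniformly in $l$.
\end{itemize}
So $(W_vV_N)(\vec\lambda)=c_NV_N(\vec\lambda)+o(1)$, with $c_N$ independent of $\vec\lambda$. Taking empty legs shows that $c_N$ converges. Hence $\V^{DT}$ is an eigenvector of $W_v$, and Lemma~\ref{lem: good} applies.
\end{proof}

\subsection{The Ward identities for the GW vertex}
Let $v\in L$ have $v_1,v_2>0$. Put $k_i=rv_i$, $n_i=\lfloor v_i\rfloor$, and $h=e^{2\pi iv}$. Let $w=v+\delta(1,-1,0)$. The insertions $\phi_{1,k_1}$, $\phi_{2,k_2}$, and $\phi_{3,-k_3}$ then have the form
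\[
\frac{d_1\one^h}{1+\delta/v_1-\psi},\qquad\frac{d_2\one^h}{1-\delta/v_2-\psi},\qquad\frac{d_3\one^{h^{-1}}}{-1-\psi}.
\]
We have $\age(h)=-n_1-n_2-n_3$. At $\delta=0$ the products in $d_1$ and $d_2$ are $(n_3+1)\cdots(-n_2-1)$ and $(n_1+1)\cdots(-n_3-1)$. The product in $d_3$ is $\prod(\delta+j)$, taken over $-\lceil v_2\rceil<j<\lceil v_1\rceil$. With $\Theta=(-1)^{n_3}(-n_3-1)!/(n_1!\,n_2!)$ we obtain
\begin{equation}\label{eq: d}
\begin{gathered}
d_1=-(-1)^{v_2}\Theta+O(\delta),\qquad d_2=(-1)^{v_3}\Theta+O(\delta),\\
\mathsf e_h\Theta\,d_3=-(-1)^{v_1}\delta+O(\delta^2).
\end{gathered}
\end{equation}
These hold both for $h=1$ and for $h\ne1$.

\begin{prop}\label{prop: framing}
$\V^{GW}$ does not depend on $w$.
\end{prop}

\begin{proof}
Each coefficient is a rational function of degree zero, so it is enough to show that it has no poles.

Stable invariants are Laurent polynomials in the $w_i$. So a pole with $w_1w_2w_3\ne0$ could come only from the last invariant in \eqref{eq: unstable}. At such a pole $w/z\in L$. Up to scaling and cyclic permutation, $w$ is then a vector $v$ as above, and the term pairs $\phi_{3,-k_3}$ with $\phi_{1,k_1}$ or $\phi_{2,k_2}$. The zero of $d_3$ cancels the pole.

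By symmetry it remains to treat $w_1=0$. Close up the first axis to $\mathcal C=\PP(1,r)$, with smooth point $\infty$. Extend its normal directions to line bundles $L_2,L_3$ with $m_2+m_3=-1/r$. Their weights at $\infty$ are $-s$ and $s$, where $s=w_3-m_3rw_1$.

Let $I_\mu$ be the generating series of disconnected equivariant invariants of $L_2\oplus L_3\to\mathcal C$ relative to $\infty$, with profile $\mu$ and with insertions $x$, $\phi_{2,k}$, and $\phi_{3,k}$. Here $\one^1$ is extended as $rw_2w_3$ times the class of the origin of $\mathcal C$. We require each component of degree zero to carry an insertion $\phi$.

The moduli spaces of relative maps to $\mathcal C$ are proper, and $T_0$ acts on them through the character $w_1$. The integrands can be expanded in powers of $1/w_3$. Hence $I_\mu$ has no pole at $w_1=0$. This stays true if we include the unstable components \eqref{eq: unstable} that involve only legs $2$ and $3$. For if $z+z'$ vanishes at $w_1=0$, then $h=1$, and $\mathsf e_h$ cancels the pole.

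We now localize. In \eqref{eq: gamma} we have $R_2+R_3=1-\epsilon$ and $a_2'=-a_3'=s/z$. The direction along $\mathcal C$ contributes only its near half. So a degree $k$ cover of $\mathcal C$ contributes $\phi_{1,k}$ and the factor $-(-1)^{km_2}/(ks)$.

Consider a rubber map with profiles $\nu$ and $\mu$ and with $b$ simple branch points. By Mumford's relation, its Hodge classes, nodes, and powers of $u$ contribute $(\hbar s)^{b+\ell(\nu)-\ell(\mu)}$. The remaining integral is that of $\prod_j\nu_j/(-rw_1-\psi)$. The rubber integral of $\psi^{b-1}$ is $1/b!$ times the double Hurwitz number \cite{LLZ}, and these numbers are the matrix entries of $\Csf^b$. Since $(-1)^{\ell(\nu)}=(-1)^{b+\ell(\mu)}$, the sum is
\[
I_\mu=\mathrm{const}\cdot(\hbar s)^{-\ell(\mu)}\Big(q^{s\Csf^{(1)}/(rw_1)}\cZ(w)\Big)\big(p_\mu^{(1)}\big),
\]
with a non-zero constant. As $s/(rw_1)=-f_1-m_3$, the series $q^{-f_1\Csf^{(1)}}\cZ(w)$ is regular at $w_1=0$. So are $f_2$ and $f_3$.
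\end{proof}

\begin{prop}\label{prop: ward GW}
$W_v\V^{GW}=0$ for all $v$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem: good} and symmetry we may take $v_1,v_2>0$. By Proposition~\ref{prop: framing} we may compute at $w=v$. Since $f_i(v)k_i=-v_{i+2}$, the identities \eqref{eq: E} turn the claim into
\[
\Big((-1)^{v_2}k_1\frac\partial{\partial p^{(1)}_{k_1}}+(-1)^{v_3}k_2\frac\partial{\partial p^{(2)}_{k_2}}\Big)\log\cZ(v)=-(-1)^{v_1}p^{(3)}_{-k_3}.
\]
The operator on the left inserts $\hbar\big((-1)^{v_2}\phi_{1,k_1}+(-1)^{v_3}\phi_{2,k_2}\big)$. By \eqref{eq: d} this vanishes at $\delta=0$. So only the unstable pairings with $\phi_{3,-k_3}$ survive, since their denominators vanish. They give
\[
-\frac{p^{(3)}_{-k_3}}{-k_3}\,\lim_{\delta\to0}\,r\,\mathsf e_hd_3\,\frac{(-1)^{v_2}d_1v_1-(-1)^{v_3}d_2v_2}\delta .
\]
By \eqref{eq: d} the limit is $(-1)^{v_1}r(v_1+v_2)=(-1)^{v_1}(-k_3)$, as required.
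\end{proof}

\subsection{The Ward identities for the resolution}\label{ss: ward Y}
For trivial $G$ we have $\Lambda_J=\F$. So (i) and Propositions~\ref{prop: ward DT} and \ref{prop: ward GW} show that the DT and GW vertices of $\C^3$ take values in $\F$ and coincide. This recovers the known equality of the two vertices \cite{LLLZ,MOOP} in our normalization.

Let $0\ne v\in L$. At a vertex $P$ of the web of $Y_G$, evaluate the tangent weights at $w=v$. This gives an integer vector $v^P$, and $W_{v^P}$ annihilates the copy of $\V^0$ at $P$. Put $\theta_P=\prod_hQ_h^{E_h|_P}$, where the equivariant classes $E_h|_P$ are also evaluated at $v$. Inserting $\sum_P\theta_PW_{v^P}$ into the definition of $\V^Y$ gives zero.

Consider a compact edge $e$ from $P$ to $P'$. Write $v^P=(k,b,c)$ with $k$ along $e$. By \eqref{eq: far} we have $v^{P'}=(-k,c-m_3k,b-m_2k)$, and $\theta_P=Q^{k[e]}\theta_{P'}$. By \eqref{eq: E}, moving $(-1)^b\cE_k(-c)$ across the pairing \eqref{eq: smooth pairing} turns it into
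\[
-(-1)^{c-m_3k}\,Q^{-k[e]}\,\cE_{-k}(m_2k-b).
\]
So the two terms belonging to $e$ cancel.

On the $i$th external leg we have $\theta_P=Q_\eta^{rv_i}$. By \eqref{eq: Y weights} and \eqref{eq: E}, moving the remaining term across \eqref{eq: leg} turns it into $(-1)^{v_{i+1}}\cE_{rv_i}(-v_{i+2})$. Hence $W_v\V^Y=0$, and (ii) is proved.

\subsection{The rank of the vertices}
It remains to prove (iii).

\smallskip
\emph{The DT vertex.} The term of lowest order in $q$ of $\V^{DT}(s_\lambda\otimes1\otimes1)$ comes from the bare leg. It is a power of $q$ times $y^{\tau_\lambda/(1-\rho_1)}$, where
\[
\tau_\lambda=\sum_{(j,l)\in\lambda}\rho_2^j\rho_3^l\in A.
\]
Series with distinct $\tau_\lambda$ are therefore linearly independent over $\F_{DT}$. By Lemma~\ref{lem: count}, $\tau_\lambda$ takes at least $\nu(d)$ values for $|\lambda|\le d$.

\smallskip
\emph{The GW vertex.} The operator $q^{f_1\Csf}$ preserves $\Lambda_{\le d}$, so we may use $\cZ(w)$ for a generic $w$. Let $F_k$ be the genus zero potential with a single insertion $\phi_{1,k}$. Then
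\begin{equation}\label{eq: classical}
\hbar^{\ell(\mu)}\,\frac{\cZ(p_\mu)}{\cZ(1)}=\prod_j(-F_{\mu_j})+O(\hbar).
\end{equation}
So it is enough to show that the $F_k$ for $k\in J$ are algebraically independent over $\C$. For such $k$ we have $\epsilon=0$, and \eqref{eq: unstable} gives $F_k=\pm x_{h(k)}+O(x^2)$.

\smallskip
\emph{The vertex of the resolution.} By Proposition~\ref{prop: gluing}(a), equation \eqref{eq: classical} also holds for $q^{f_1\Csf}\V^Y$. Let $P$ be the vertex on the first leg, and let $z=rw_1/k$. Now $F_k$ is a non-zero constant times $\mathcal J(z)|_P$, where $\mathcal J$ is the equivariant $J$-function of $Y_G$ at the point $\sum E_h\log Q_h$. We evaluate it as in \cite{FL}.

Write $E_j=E_{h(j)}$ for $j\in J$. The mirror theorem \cite{CCIT} states that
\[
\mathcal J(z)=\sum_\gamma\prod_{j\in J}t_j^{E_j/z+E_j\cdot\gamma}\prod_D\frac{\Gamma(1+D/z)}{\Gamma(1+D/z+D\cdot\gamma)}.
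\]
Here $\gamma$ runs over effective classes and $D$ over toric divisors. Each $t_j/Q_{h(j)}$ is a series in effective classes with constant term $1$. No non-compact divisor enters the mirror map, because a corner of the triangle is not a convex combination of its other lattice points. The $t_j$ are algebraically independent, since distinct monomials in them have distinct leading terms.

Let $D_1$ be the proper transform of the first coordinate plane. At $P$ we have $E_1/z=k$, while $D_1$ and the other $E_j$ vanish. So a term is zero unless $D_1\cdot\gamma\ge0$ and all the exponents $\gamma_j$ of the $t_j$ are non-negative. The linear equivalence $rD_1+\sum jE_j\sim0$ gives
\[
r\,D_1\cdot\gamma+\sum_{j\in J}j\gamma_j=k .
\]
Thus $F_k$ is a multiple of $t_k$ plus a polynomial in the $t_j$ with $j<k$.

The monomial $t_k$ does occur. As the cone of $P$ is unimodular, there is an integral class $\gamma$ with the required degrees on the divisors that miss $P$. It is effective because these degrees are non-negative. Its coefficient is non-zero for generic $w$. So the $F_k$ for $k\in J$ are algebraically independent.

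This gives (iii) for $\V^Y$ over $\F_{GW}$. The matrix of $\V^Y$ has entries in $\F$, so its rank is the same over every extension. Theorem~\ref{thm: local} is proved. \qed

\appendix
\section{Colored 2D partitions}

\begin{lemma}\label{lem: count}
The elements $\tau_\lambda\in A$ with $|\lambda|\le d$ take at least $\nu(d)$ distinct values.
\end{lemma}

The proof passes through a product formula of the type conjectured for $\Z_3$ in \cite{GLM}, and more generally by Paul Johnson.

\begin{proof}
Let $G$ act on $\C^2$ through the last two coordinates, and let $\mathcal H=\Hilb^n(\C^2)$. The generator $h=h(1)$ has $h_2+h_3=1-1/r$. Let it act on an auxiliary space $\C^N$ by the scalar $e^{2\pi i/r}$.

We use the McKay correspondence of Batyrev \cite{Batyrev,Yasuda}. Let a finite group act on a smooth variety without reflections. Then the stringy $E$-function of the quotient is the sum, over twisted sectors $F$, of $E(F)\,\mathbb L^{\age(F)}$, where $\mathbb L=E(\C)$. It is invariant under proper crepant birational maps.

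Apply this to
\[
(\mathcal H\times\C^N)/G\longrightarrow(\C^{2n}\times\C^N)/(S_n\times G).
\]
For large $N$, the sectors over different elements of $G$ involve disjoint ranges of powers of $\mathbb L$. So we may compare the sectors over $h$ alone.

On $\mathcal H$, the element $h$ multiplies the symplectic form by $e^{-2\pi i/r}$. Its tangent weights in $[0,1)\cap\frac1r\Z$ therefore come in pairs with sum $1-1/r$. So every component of $\mathcal H^G$ has age $n(1-1/r)$.

On $\C^{2n}$ the sectors are indexed by partitions of $n$. A $k$-cycle contributes $k-1+\{kh_2\}+\{kh_3\}$ to the age. It contributes $2$ to the dimension if $r$ divides $k$, and $0$ otherwise. Hence
\[
\sum_nE\big(\Hilb^n(\C^2)^G\big)\,t^n=\prod_{k\ge1}\frac1{1-\mathbb L^{a(k)}t^k},
\]
where $a(k)=\lfloor k/r\rfloor+\age h(k)-1$ if $r\nmid k$, and $a(k)=k/r+1$ otherwise. We have $a(k)=0$ exactly when $k\in J$.

Now set $\mathbb L=0$. A generic positive one-parameter subgroup paves each component of $\mathcal H^G$ by affine spaces. A compact component has exactly one cell of dimension zero. Conversely, the repelling set of such a cell is open in its component and lies in the punctual Hilbert scheme, so the component is compact. The number of compact components with $n\le d$ is therefore $\nu(d)$.

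Each component contains a monomial ideal, and so has a class $\tau_\lambda$. Suppose that two compact components have the same class. Their representations of $G$ then differ by $l\ge0$ copies of the regular representation. The locus of invariant ideals with a given representation is irreducible \cite{MS}. If $l>0$, one component would contain the union of a point of the other with any $l$ distinct free orbits, and so would not be compact. Hence $l=0$ and the two components coincide.
\end{proof}

\end{document}
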